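\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,paralist}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Lip}{\mathcal L}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ddc}{dd^c}
\newcommand{\sq}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\diam}{diam}

\title{\sc The distance at time zero of a K\"ahler-Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every smooth K\"ahler-Ricci flow on a compact manifold attains,
at time zero, the intrinsic distance of its initial current. The convergence
holds almost everywhere in general, and uniformly under a sharp, doubly
logarithmic continuity assumption on the potentials. We deduce that every
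compact surface of bounded integral curvature, with or without cusps, is the
Gromov-Hausdorff initial condition of a Ricci flow, although not always of one
with bounded total curvature.
\end{abstract}

\section{Introduction}

Let $X$ be a compact connected K\"ahler manifold of complex dimension $n$, and
write $d^c=i(\bar\partial-\partial)$. For K\"ahler metrics, the Ricci flow
$\partial_tg=-2\Ric$ of \cite{Ham82} becomes
\begin{equation}\label{eq:krf}
  \partial_t\,\omega(t)=\ddc\log\omega(t)^n .
\end{equation}
This equation can be started from very rough data.

\begin{thm}{\rm(Guedj-Zeriahi \cite{GZ17}, Di Nezza-Lu \cite{DL17}.)}
\label{thm:GZ}
Let $\omega_0$ be a closed positive $(1,1)$-current on $X$ which lies in a
K\"ahler class and has vanishing Lelong numbers. Then for some $T>0$ there is a
unique smooth solution $(\omega(t))_{t\in(0,T)}$ of \eqref{eq:krf} with
$\omega(t)\to\omega_0$ weakly as $t\searrow0$.
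\end{thm}

Conversely, each smooth solution on $(0,T)$ has a weak limit $\omega_0$, as we
recall below. We call it the \textbf{initial current}.

Our subject is the geometric side of this initial value problem. Do the
Riemannian distances $d_t$ of $\omega(t)$ converge as $t\searrow0$? If so, how
is the limit read off from $\omega_0$? Deruelle, Guedj, Guenancia and Zeriahi
\cite{DGGZ25} give sufficient conditions on $\omega_0$ for Gromov-Hausdorff
convergence. To our knowledge, even for currents with H\"older continuous
potentials, it was not known whether all sequences $t_i\searrow0$ lead to the
same limit.

The problem has been studied most closely for $n=1$. A \textbf{compact
Reshetnyak surface} is a closed surface $\Sigma$ with a metric $e^{2u}g_*$,
where $g_*$ is smooth, $u$ is locally a difference of subharmonic functions,
and the length distance $d_u$ is finite and induces the topology of $\Sigma$.
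These are Alexandrov's surfaces of bounded integral curvature \cite{Res93}. The
curvature is a signed measure whose atoms have mass at most $2\pi$, and an atom
of mass $2\pi$ is called a \textbf{cusp}. Work of Richard \cite{Ric18} under a
lower curvature bound was recently extended as follows.

\begin{thm}{\rm(Deruelle-Guedj-Guenancia-Zeriahi \cite{DGGZ25}, Flaim-Royo
Abrego \cite{FRA26}.)}\label{thm:nocusp}
Every orientable compact Reshetnyak surface without cusps is the
Gromov-Hausdorff limit, as $t\searrow0$, of a smooth Ricci flow.
\end{thm}

Whether existence persists in the presence of cusps is left as an open question
in \cite{FRA26}. We will solve the general problem first and then answer this
question.

A function $f$ is $1$-Lipschitz for a K\"ahler metric $\omega$ exactly when
$df\wedge d^cf\le\omega$. For a closed positive current $\omega_0$ we therefore
put
\[
 \Lip(\omega_0):=\bigl\{f\in W^{1,2}(X,\R):\ df\wedge d^cf\le\omega_0\bigr\},
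 \qquad
 d_{\omega_0}(x,y):=\sup_{f\in\Lip(\omega_0)}\bigl(f(x)-f(y)\bigr).
\]
The supremum is meant in the lattice sense: $d_{\omega_0}$ is the least
measurable function on $X\times X$, up to null sets, which dominates each
$f(x)-f(y)$ almost everywhere. Such functions $f$ were introduced by Dinh and
Sibony \cite{DS06}, and defining a rough distance by duality goes back at least
to De Cecco and Palmieri \cite{DP91}.

\begin{thm}{\rm(Main theorem.)}\label{thm:main}
Let $(\omega(t))_{t\in(0,T)}$ be any smooth K\"ahler-Ricci flow on $X$, with
initial current $\omega_0$. Then
\[
 d_t\longrightarrow d_{\omega_0}\quad\text{as }t\searrow0,
 \quad\text{almost everywhere and in }L^2(X\times X).
\]
Suppose in addition that the local potentials $\varphi_0$ of $\omega_0$ satisfy
\begin{equation}\label{eq:loglog}
 |\varphi_0(x)-\varphi_0(y)|\le C\Bigl(\log\log\frac1{|x-y|}\Bigr)^{-\gamma}
\end{equation}
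for nearby $x,y$ and some $\gamma>1$. Then every $f\in\Lip(\omega_0)$ has a
continuous representative, the supremum defining $d_{\omega_0}$ can be taken
pointwise, and $d_t\to d_{\omega_0}$ uniformly. In particular $(X,d_t)$
converges in the Gromov-Hausdorff sense to the metric quotient of
$(X,d_{\omega_0})$.

The condition $\gamma>1$ is sharp: there is a flow on $\mathbb CP^1$ satisfying
\eqref{eq:loglog} with $\gamma=1$ whose diameter tends to infinity as
$t\searrow0$.
\end{thm}

No curvature assumption is made on the flow or on $\omega_0$. The current may
degenerate on open sets, and its class need not be K\"ahler. Two special cases
are worth recording.

\begin{cor}\label{cor:cases}
In the setting of Theorem \ref{thm:main}, assume \eqref{eq:loglog} with
$\gamma>1$.
\begin{compactenum}[(i)]
\item If $\omega_0$ is a smooth K\"ahler form outside a proper analytic subset
$Z$, then $(X,d_t)$ converges to the metric completion of
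$(X\setminus Z,\omega_0)$.
\item If $\omega_0$ is singular with respect to Lebesgue measure, then
$\diam(X,d_t)\to0$.
\end{compactenum}
\end{cor}

For surfaces with cusps, the answer depends on which flows are admitted. We
settle both natural versions of the question.

\begin{thm}\label{thm:cusps}
\begin{compactenum}[(i)]
\item Every compact Reshetnyak surface $(\Sigma,d_u)$ is the Gromov-Hausdorff
limit, as $t\searrow0$, of a smooth Ricci flow on $\Sigma$. More precisely,
there is a continuous surjection $\phi:\Sigma\to\Sigma$ such that
$d_t(x,y)\to d_u(\phi(x),\phi(y))$ uniformly.
\item There is a compact Reshetnyak sphere with one cusp which is not the
Gromov-Hausdorff limit, as $t\searrow0$, of any Ricci flow on $S^2$ with
$\sup_t\int|K|\,dA<\infty$.
\end{compactenum}
\end{thm}

Without cusps, $\phi$ is the identity. Otherwise our construction changes the
conformal structure, and $\phi$ is not injective.

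These results relate to earlier work as follows.
\begin{itemize}
\item The classical way to control distances near $t=0$, used for example by
Simon \cite{Sim12} and in \cite{Ric18}, combines a lower curvature bound with
an upper bound $C/t$ and the distortion estimate of Hamilton and Perelman
\cite[\S8]{Per02}. Corollary \ref{cor:distortion} below involves only the
scalar curvature at the two endpoints.
\item H\"older bounds on potentials give H\"older bounds on distances, by work
of Li \cite{Li21}. Estimates of this kind yield limits along subsequences.
Theorem \ref{thm:main} shows that there is a single limit and identifies it.
\item Topping and Yin \cite{TY21} construct Ricci flows on surfaces from
nonatomic measures, and find one that attains the Euclidean distance without
being the static flow. On a compact manifold, Theorem \ref{thm:main} shows that
the singular part of $\omega_0$ never affects the limit, because
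$df\wedge d^cf$ is absolutely continuous.
\end{itemize}

Part of our argument parallels an idea of Giesen and Topping \cite{GT11}. The lower
bound for the scalar curvature needs no information about the initial data
(on noncompact manifolds this is due to Chen \cite{Che09}). They turn it into a
lower barrier for the flow, and then reach rough data as a limit of better
flows ordered by the comparison principle. Here the same bound makes the
potential concave in time, and gives the analogous barrier for the volume form.
The new observation is that the \emph{excess} of the scalar curvature over its
lower bound controls how fast distances can shrink, while concavity makes this
excess integrable.

We fix notation in the next paragraph. Section \ref{sect:estimates} contains
the a priori estimates; the main one adapts a computation of Bamler and Zhang
\cite{BZ17}. In Section \ref{sect:limit} we regularise a current together with
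a function in $\Lip(\omega_0)$, and prove Theorem \ref{thm:main} and Corollary
\ref{cor:cases}. Section \ref{sect:cusps} proves Theorem \ref{thm:cusps}.
Standard facts are collected in the appendix.

\subsection*{K\"ahler-Ricci flows and their potentials}

After rescaling we may assume that $T>1$. Put $\omega_*:=\omega(1)$. Integrals
and $L^p$ norms on $X$ refer to $\omega_*^n$, and constants $C$ may depend on
the flow but not on $t$. We abbreviate $\sq f:=df\wedge d^cf$. With
\[
 \theta_t:=\omega_*+(t-1)\ddc\log\omega_*^n,\qquad
 \varphi(t):=\int_1^t\log\frac{\omega(\tau)^n}{\omega_*^n}\,d\tau,
\]
we have $\omega(t)=\theta_t+\ddc\varphi(t)$ and $\ddot\varphi=-R$, where $R$ is
the Riemannian scalar curvature. The maximum principle gives $R\ge-n/t$. We set
\begin{equation}\label{eq:psi}
 S:=R+\frac nt\ge0,\qquad \psi:=\varphi+nt(1-\log t),
\end{equation}
so that
\[
 \dot\psi=\log\frac{\omega(t)^n}{t^n\omega_*^n},\qquad \ddot\psi=-S,\qquad
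 \psi(1)=n,\qquad\dot\psi(1)=0 .
\]
Thus $\psi$ is concave and increasing on $(0,1]$. In particular we have the
barrier $\omega(t)^n\ge t^n\omega_*^n$.

The volumes $\int\omega(t)^n$ are cohomological, and hence bounded for $t\le1$.
So Jensen's inequality gives $\int\dot\psi(t)\le C(1-\log t)$. It follows that
$\psi(t)$ decreases, as $t\searrow0$, to a $\theta_0$-plurisubharmonic function
$\varphi_0\in L^1$, with
\begin{equation}\label{eq:L1}
 \int\bigl(\psi(t)-\varphi_0\bigr)\le Ct\log\tfrac1t
 \qquad\text{for }t\le\tfrac12 .
\end{equation}
The initial current is $\omega_0=\theta_0+\ddc\varphi_0$. Jensen's inequality
in time gives
$e^{(\varphi(t)-\varphi_0)/t}\le\frac1t\int_0^te^{\dot\varphi}\,d\tau$, and the
right-hand side is integrable over $X$. Hence $e^{-\varphi_0/t}\in L^1$ for
every $t\in(0,1]$, and all Lelong numbers of $\omega_0$ vanish.

\section{Estimates from the lower scalar curvature bound}
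\label{sect:estimates}

\subsection{Distance distortion}

Along a Ricci flow the heat equation preserves Lipschitz bounds, a fact
exploited by McCann and Topping \cite{MT10}. We also need to know how fast a
Lipschitz solution can move. The following is a variant of
\cite[Lemma 3.1]{BZ17}, which treats bounded solutions.

\begin{lemma}\label{lemma:heat}
Let $(g(t))_{t\in[0,t_1]}$ be a smooth Ricci flow on a closed manifold of real
dimension $m$. Let $f$ be a smooth solution of $\partial_tf=\Delta f$ with
$|\nabla f|\le1$ at $t=0$. Then for $t>0$,
\[
 |\nabla f|\le1\qquad\text{and}\qquad
 |\partial_tf|^2\le2\Bigl(R+\frac{4m}t\Bigr).
\]
\end{lemma}
\begin{proof}
With $\Box:=\partial_t-\Delta$ we have
\[
 \Box|\nabla f|^2=-2|\nabla^2f|^2,\qquad
 \Box\Delta f=2\langle\Ric,\nabla^2f\rangle,\qquad
 \Box R=2|\Ric|^2 .
\]
The first identity gives $|\nabla f|\le1$, and the last gives
$R\ge-\frac m{2t}$. Fix $\lambda>0$ and a sign, and consider
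\[
 P:=\pm\Delta f-\frac\lambda2R-\frac{1-|\nabla f|^2}\lambda-\frac{2m\lambda}t .
\]
Since $2|\langle\Ric,\nabla^2f\rangle|\le\lambda|\Ric|^2+\lambda^{-1}|\nabla^2f|^2$,
\[
 \Box P\le-\frac{|\nabla^2f|^2}\lambda+\frac{2m\lambda}{t^2}
 \le-\frac{(\Delta f)^2}{m\lambda}+\frac{2m\lambda}{t^2}.
\]
For small $t$ we have $P<0$. At a first zero of $P$ we would have $\Box P\ge0$
and $\pm\Delta f\ge\frac{7m\lambda}{4t}$, and the latter forces $\Box P<0$.
Hence $P<0$ throughout, and so
$|\Delta f|\le\frac1\lambda+\frac\lambda2(R+\frac{4m}t)$. Now optimise over
$\lambda$ at each point.
\end{proof}

For our K\"ahler-Ricci flow, define
\begin{equation}\label{eq:E}
 E(x,t):=\int_0^t\sqrt{2S(x,\tau)}\,d\tau+8\sqrt{nt}\ \in(0,\infty].
\end{equation}

\begin{cor}\label{cor:distortion}
Let $0<s\le t<T$. If $f$ solves the heat equation on $[s,t]$ and
$|\nabla f|\le1$ at time $s$, then $|f(x,t)-f(x,s)|\le E(x,t)$. This includes
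$s=0$ if the flow is smooth up to time zero. Moreover
\begin{equation}\label{eq:distortion}
 d_s(x,y)\le d_t(x,y)+E(x,t)+E(y,t)\qquad\text{for all }x,y\in X.
\end{equation}
\end{cor}
\begin{proof}
Apply Lemma \ref{lemma:heat} from time $s$ with $m=2n$. Since $R\le S$, it
gives $|\partial_\tau f|\le\sqrt{2S}+4\sqrt{n/(\tau-s)}$, which we integrate.
As $f(\cdot,t)$ is $1$-Lipschitz for $d_t$, we obtain
$f(y,s)-f(x,s)\le d_t(x,y)+E(x,t)+E(y,t)$. Finally let $f(\cdot,s)$ run through
smooth $1$-Lipschitz approximations of $d_s(x,\cdot)$.
\end{proof}

\subsection{Bounds for the error term}

\begin{lemma}\label{lemma:E}
For $t\in(0,\frac12]$ the following hold.
\begin{compactenum}[(i)]
\item $\|E(\cdot,t)\|_{L^2}\le C\sqrt t\,\log\frac1t$.
\item If \eqref{eq:loglog} holds with $\gamma>1$, then
$\sup_XE(\cdot,t)\le C(\log\frac1t)^{(1-\gamma)/2}$.
\end{compactenum}
\end{lemma}
\begin{proof}
Since $\ddot\psi=-S$, we have
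$\int_s^t(\tau-s)S\,d\tau=\psi(t)-\psi(s)-(t-s)\dot\psi(t)$. Letting
$s\searrow0$ gives
\begin{equation}\label{eq:U}
 U(\cdot,t):=\int_0^t\tau S\,d\tau=\psi(t)-\varphi_0-t\dot\psi(t).
\end{equation}
Put $t_j:=t^{2^j}$. The Cauchy-Schwarz inequality on each interval
$[t_{j+1},t_j]$ yields
\begin{equation}\label{eq:blocks}
 E(x,t)\le\sum_{j\ge0}\sqrt{2\,U(x,t_j)\log\tfrac1{t_j}}+8\sqrt{nt}.
\end{equation}

(i) By \eqref{eq:L1}, \eqref{eq:U} and $\dot\psi\ge0$ we have
$\int U(\cdot,t)\le Ct\log\frac1t$. Now take $L^2$ norms in \eqref{eq:blocks}.

(ii) Mollifying at a small scale $r$ and adding a constant, we find a smooth
function $h$ with
\[
 \varphi_0\le h\le\varphi_0+C(\log\log\tfrac1r)^{-\gamma},\qquad
 \ddc h\le Cr^{-2}\omega_* .
\]
At a maximum point of $\varphi(t)-h$ we have $\omega(t)\le Cr^{-2}\omega_*$,
and hence $\dot\varphi\le C\log\frac1r$. By Dini's argument,
$\limsup_{s\searrow0}\max(\varphi(s)-h)\le0$. Therefore
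$\varphi(t)\le h+Ct\log\frac1r$. With $r=\exp(-t^{-1/2})$, this and
\eqref{eq:U} give $U(\cdot,t)\le C(\log\frac1t)^{-\gamma}$ for small $t$, and
thus for all $t\le\frac12$. The $j$-th term of \eqref{eq:blocks} is then at
most $C(2^j\log\frac1t)^{(1-\gamma)/2}$, and these terms are summable.
\end{proof}

\section{The distance at time zero}\label{sect:limit}

The estimates above already imply that $d_t$ converges. To identify the limit
we have to start the heat equation at time zero from an arbitrary
$f\in\Lip(\omega_0)$, and we do this by approximation.

\subsection{Approximation}

We glue local convolutions of the potential as in \cite{Dem92,BK07}. The
additional point is that $f$ can be glued using the same weights.

\begin{lemma}\label{lemma:reg}
Let $f\in\Lip(\omega_0)$. There are positive numbers $\delta_k\to0$ and smooth
functions $\Phi_k\ge\varphi_0$ and $f_k$, with $\Phi_k\to\varphi_0$ in $L^1$
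and $f_k\to f$ in $L^2$, such that
\[
 \omega_k:=\theta_0+\delta_k\omega_*+\ddc\Phi_k
\]
is a K\"ahler form and $\sq{f_k}\le\omega_k$.
\end{lemma}
\begin{proof}
Choose finitely many coordinate balls $B_j$, on which $\theta_0=\ddc h_j$, and
functions $\chi_j\in C_c^\infty(B_j)$ with $\sum\chi_j^2=1$. Convolving in the
$j$-th chart with a radial mollifier $\rho_\varepsilon$, put
\[
 v_j:=(h_j+\varphi_0)*\rho_\varepsilon-h_j\ge\varphi_0,\qquad
 F_j:=f*\rho_\varepsilon .
\]
By Jensen's inequality,
\begin{equation}\label{eq:local}
 \theta_0+\ddc v_j=\omega_0*\rho_\varepsilon\ge\sq f*\rho_\varepsilon\ge\sq{F_j}.
\end{equation}

Fix $\delta>0$. We claim that for small $\varepsilon$,
\begin{equation}\label{eq:overlap}
 |v_j-v_l|\le\delta\quad\text{and}\quad|F_j-F_l|\le\delta\qquad
 \text{on }\operatorname{supp}\chi_j\cap\operatorname{supp}\chi_l .
\end{equation}
The first bound follows from Lemma \ref{lemma:BK}. For the second, let
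$B=B(x,C\varepsilon)$. By the Poincar\'e inequality, both $F_j(x)$ and $F_l(x)$
differ from the mean of $f$ over $B$ by at most
\[
 C\Bigl(\varepsilon^{2-2n}\int_B|\nabla f|^2\Bigr)^{1/2}
 \le C\Bigl(\varepsilon^{2-2n}\int_B\omega_0\wedge\omega_*^{n-1}\Bigr)^{1/2}.
\]
In each chart the Lelong ratios of $\omega_0$ are upper semicontinuous in the
centre and decrease to zero with the radius. So the right-hand side tends to
zero uniformly in $x$.

Now define
\[
 \Phi:=\delta\log\sum_j\chi_j^2e^{v_j/\delta},\qquad
 p_j:=\chi_j^2e^{(v_j-\Phi)/\delta},\qquad F:=\sum_jp_jF_j .
\]
Then $\sum p_j=1$ and $\Phi\ge\varphi_0$. On $\operatorname{supp}\chi_j$ we
have $|\Phi-v_j|\le\delta$ and $|F-F_j|\le\delta$. We compute on the dense open
set where each $\chi_j$ is either nonzero or locally zero, summing over the
nonzero ones. With $w_j:=v_j+\delta\log\chi_j^2$ we have
$dp_j=\delta^{-1}p_j\,d(w_j-\Phi)$, and hence
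\begin{align*}
 \ddc\Phi&=\sum p_j\,\ddc w_j+\frac1\delta\sum p_j\sq{w_j-\Phi},\\
 dF&=\sum p_j\,dF_j+\frac1\delta\sum p_j(F_j-F)\,d(w_j-\Phi).
\end{align*}
Also
$p_j\,\ddc\log\chi_j^2=2e^{(v_j-\Phi)/\delta}(\chi_j\ddc\chi_j-\sq{\chi_j})\ge-C\omega_*$,
with $C$ independent of $\delta$ and $\varepsilon$. So the first identity and
\eqref{eq:local} give
\[
 \theta_0+C\delta\omega_*+\ddc\Phi\ \ge\
 \sum p_j\sq{F_j}+\frac1\delta\sum p_j\sq{w_j-\Phi}=:A .
\]
The second identity and the Cauchy-Schwarz inequality give
\[
 \sq F\le\Bigl(1+\frac1\delta\sum p_j(F_j-F)^2\Bigr)A\le(1+\delta)A .
\]
By continuity, $\sq F\le(1+\delta)(\theta_0+C\delta\omega_*+\ddc\Phi)$ on all
of $X$. Take $\delta=1/k$ and a sufficiently small $\varepsilon\le1/k$, and put
$\delta_k:=(C+1)\delta$, $\Phi_k:=\Phi$ and $f_k:=F/\sqrt{1+\delta}$.
\end{proof}

The class of $\theta_t+\delta_k\omega_*$ is K\"ahler at $t=0$ and at $t=1$. By
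Theorem \ref{thm:TZ}, the flow starting at $\omega_k$ exists on $[0,1]$. We
write it as
\[
 \omega_k(t)=\theta_t+\delta_k\omega_*+\ddc\varphi_k(t),\qquad
 \dot\varphi_k=\log\frac{\omega_k(t)^n}{\omega_*^n},\qquad\varphi_k(0)=\Phi_k .
\]
These flows lie above the given flow at the level of potentials, and converge
to it. The argument is close to the uniqueness proof in \cite{DL17}.

\begin{lemma}\label{lemma:stability}
For each $t\in(0,1]$ we have $\varphi_k(t)\to\varphi(t)$ uniformly on $X$.
\end{lemma}
\begin{proof}
Since $\psi(s)\searrow\varphi_0\le\Phi_k$, Dini's argument gives
$\limsup_{s\searrow0}\max(\varphi(s)-\varphi_k(s))\le0$. Lemma
\ref{lemma:comparison} then shows that $\varphi\le\varphi_k$.

For the upper bound, fix $s\in(0,1)$. Put $\lambda:=1/(1-s)$ and
$\tilde\varphi(t):=\lambda\varphi(s+t/\lambda)$ for $t\in[0,1]$. Then
\[
 \tilde\omega(t):=\lambda\omega(s+t/\lambda)
 =\theta_t+(\lambda-1)\omega_*+\ddc\tilde\varphi,\qquad
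 \partial_t\tilde\varphi=\log\frac{\tilde\omega^n}{\omega_*^n}-n\log\lambda .
\]
Concavity gives $\psi(s)\ge(1-s)\varphi_0+sn$, which says that
$\varphi_0-\tilde\varphi(0)\le\lambda ns\log\frac1s$. The function
$\tilde\varphi(0)$ is continuous and the $\Phi_k$ are uniformly
quasi-plurisubharmonic, so Hartogs' lemma yields
$\limsup_k\max(\Phi_k-\tilde\varphi(0))\le\lambda ns\log\frac1s$. Once
$\delta_k\le\lambda-1$, Lemma \ref{lemma:comparison} applies to $\varphi_k$ and
$\tilde\varphi$. We obtain
\[
 \limsup_{k\to\infty}\max_X\bigl(\varphi_k(t)-\lambda\varphi(s+t/\lambda)\bigr)
 \le\lambda ns\log\tfrac1s+n\log\lambda .
\]
Now let $s\searrow0$.
\end{proof}

\begin{prop}\label{prop:transport}
For every $f\in\Lip(\omega_0)$ and $t\in(0,\frac12]$ there is a function $f^t$
which is $1$-Lipschitz for $d_t$ and satisfies
$\|f^t-f\|_{L^2}\le C\sqrt t\log\frac1t$.
\end{prop}
\begin{proof}
Define $\psi_k$ and $E_k$ for the flows $\omega_k(t)$ by \eqref{eq:psi} and
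\eqref{eq:E}. Their volumes are uniformly bounded, so \eqref{eq:L1} holds for
$\psi_k(t)-\Phi_k$, uniformly in $k$. By concavity and Lemma
\ref{lemma:stability}, for $t\le\frac12$ and large $k$,
\[
 \dot\psi_k(t)\ge2\bigl(\psi_k(1)-\psi_k(\tfrac12)\bigr)\ge-C .
\]
The proof of Lemma \ref{lemma:E}(i) therefore gives
$\|E_k(\cdot,t)\|_{L^2}\le C\sqrt t\log\frac1t$, uniformly in $k$.

Let $f_k(t)$ solve the heat equation along $\omega_k(t)$ with $f_k(0)=f_k$. By
Lemma \ref{lemma:heat} and Corollary \ref{cor:distortion},
\[
 \sq{f_k(t)}\le\omega_k(t),\qquad|f_k(t)-f_k|\le E_k(\cdot,t).
\]
By Lemma \ref{lemma:stability}, $\omega_k(t)\to\omega(t)$ weakly. So by Lemma
\ref{lemma:closed} a subsequence of $f_k(t)$ converges in $L^2$ to some $f^t$
with $\sq{f^t}\le\omega(t)$. This function has the required properties.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:cases}}

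\begin{proof}[Proof of \textbf{Theorem \ref{thm:main}}]
The set $G:=\{E(\cdot,\frac12)<\infty\}$ has full measure by Lemma
\ref{lemma:E}(i), and $E(x,t)\to0$ as $t\searrow0$ for $x\in G$. For $x,y\in G$,
the estimate \eqref{eq:distortion} shows that
$\limsup_{s\searrow0}d_s(x,y)\le\liminf_{t\searrow0}d_t(x,y)$. Hence $d_t$
converges on $G\times G$ to a finite pseudometric $\bar d$, and
\begin{equation}\label{eq:dbar}
 \bar d(x,y)\le d_t(x,y)+E(x,t)+E(y,t).
\end{equation}
Taking $t=\frac12$ in \eqref{eq:distortion} provides a dominating function. So
the convergence holds in $L^2(X\times X)$, and
$d_t(x,\cdot)\to\bar d(x,\cdot)$ in $L^2(X)$ for each $x\in G$. Since
$\sq{d_t(x,\cdot)}\le\omega(t)$, Lemma \ref{lemma:closed} gives
$\bar d(x,\cdot)\in\Lip(\omega_0)$.

By \eqref{eq:dbar}, each set $\{E(\cdot,t)\le\varepsilon\}$ has a finite
$3\varepsilon$-net for $\bar d$. As $t\searrow0$ these sets exhaust $G$, so
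there is a $\bar d$-dense sequence $(x_i)$ in $G$. Then
$\bar d(x,y)=\sup_i\bigl(\bar d(x_i,x)-\bar d(x_i,y)\bigr)$ on $G\times G$,
which proves that $\bar d\le d_{\omega_0}$ almost everywhere.

Conversely, let $f\in\Lip(\omega_0)$. Proposition \ref{prop:transport} gives
$f^t(x)-f^t(y)\le d_t(x,y)$, with $f^t\to f$ in $L^2$. In the limit,
\begin{equation}\label{eq:fLip}
 f(x)-f(y)\le\bar d(x,y)\qquad\text{almost everywhere.}
\end{equation}
Thus $\bar d=d_{\omega_0}$ almost everywhere.

Now assume \eqref{eq:loglog} with $\gamma>1$. Then $G=X$ and
$e(t):=\sup_XE(\cdot,t)\to0$, by Lemma \ref{lemma:E}(ii). For $s\le t$,
\[
 |d_s(x,y)-d_s(x',y')|\le d_t(x,x')+d_t(y,y')+4e(t).
\]
Choosing first $t$ and then a finite net for $d_t$, we see that the pointwise
convergence $d_s\to\bar d$ is uniform. In particular $\bar d$ is continuous. By
\eqref{eq:fLip}, every $f\in\Lip(\omega_0)$ has a continuous representative
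which is $1$-Lipschitz for $\bar d$. As $\bar d(x,\cdot)\in\Lip(\omega_0)$ for
every $x$, the pointwise supremum equals $\bar d$.

For the last assertion, write $s=\log\frac1{|z|}$. Let $\omega_0$ be the area
form of a metric on $\mathbb CP^1$ which is smooth away from $0$ and equals
$(|z|s\log s)^{-2}|dz|^2$ near $0$. It has a radial local potential with
gradient of size $O\bigl(1/(|z|s\log^2s)\bigr)$, so \eqref{eq:loglog} holds
with $\gamma=1$. Theorem \ref{thm:GZ} provides a flow. The truncations of
$\log\log s$ near $0$ extend to elements of $\Lip(\omega_0)$. Hence
$d_{\omega_0}$ is essentially unbounded, and $\diam(X,d_t)\to\infty$.
\end{proof}

\begin{proof}[Proof of \textbf{Corollary \ref{cor:cases}}]
(i) Let $d$ be the Riemannian distance of $(X\setminus Z,\omega_0)$. Every
$f\in\Lip(\omega_0)$ is $1$-Lipschitz for $d$. Conversely, the truncations of
$d(x,\cdot)$ lie in $W^{1,2}(X\setminus Z)$. Since $Z$ has real codimension at
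least two, they lie in $W^{1,2}(X)$ and hence in $\Lip(\omega_0)$. So
$d_{\omega_0}=d$ on $X\setminus Z$, and this set is dense because
$d_{\omega_0}$ is continuous.

(ii) In this case $\Lip(\omega_0)$ consists of the constants.
\end{proof}

\section{Surfaces with cusps}\label{sect:cusps}

\subsection{Existence}

Let $(\Sigma,d_u)$ be a compact Reshetnyak surface with curvature measure
$\kappa$. In a conformal coordinate we again write the metric as
$e^{2u}|dz|^2$, so that
\begin{equation}\label{eq:riesz}
 u(z)=-\frac1{2\pi}\int\log|z-\zeta|\,d\kappa(\zeta)+\text{a harmonic function}.
\end{equation}
There are finitely many cusps. On each compact set avoiding them, $e^u\in L^p$
for some $p>2$; see \cite[Theorem 1]{BM91}. We first check that $d_u$ is a
distance of the kind appearing in Theorem \ref{thm:main}.

\begin{lemma}\label{lemma:SobLip}
A continuous function $f$ on $\Sigma$ is $1$-Lipschitz for $d_u$ if and only if
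$f\in W^{1,2}_{\rm loc}$ away from the cusps and $|\nabla f|\le e^u$ almost
everywhere.
\end{lemma}
\begin{proof}
Necessity follows by restricting $f$ to coordinate lines. For sufficiency, let
$N$ be the set of points $x$ at which $\log|x-\cdot|$ is not locally
$|\kappa|$-integrable. It is polar, so it has Hausdorff dimension zero. By
Morrey's inequality, $f$ is locally H\"older continuous away from the cusps.
Hence $f(N)$ is a null set.

Fix $x\notin N$, and let $|\xi|\le2$. In \eqref{eq:riesz}, the harmonic part
and the region $|\zeta-x|\ge\sqrt r$ contribute $O(\sqrt r)$ to
$u(x+r\xi)-u(x)$. The remaining contribution is bounded by
\[
 \int_{|\zeta-x|<\sqrt r}\Bigl(C+\log^+\frac r{|x-\zeta|}
 +\log^+\frac r{|x+r\xi-\zeta|}\Bigr)\,d|\kappa|(\zeta).
\]
The mass of this region tends to zero with $r$, and so do the integrals of the
first two terms. Applying Jensen's inequality to the third term, we find that
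$e^{u(x+r\xi)}\to e^{u(x)}$ in $L^4(\{|\xi|\le2\})$. The functions
$(f(x+r\xi)-f(x))/r$ are therefore bounded in $W^{1,4}$, and all their uniform
limits are $e^{u(x)}$-Lipschitz. So the pointwise Lipschitz constant of $f$ at
$x$ is at most $e^{u(x)}$.

For a rectifiable curve $c$ it follows that $f(c\setminus N)$ has measure at
most $\int_ce^u$. Since $f(N)$ is null, the same bound holds for the interval
$f(c)$.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:cusps}(i)}]
We widen each cusp to a cone by inserting a square. We then give the square a
weight so degenerate that it is invisible to the limit distance. Assume for now
that $\Sigma$ is orientable.

\emph{Step 1: the shape of a cusp.} Centre a chart $\{|z|<1\}$ at a cusp, so
small that $\nu:=\kappa-2\pi\delta_0$ has total variation at most $1$ there.
Put $z=e^{-s+i\vartheta}$, and write the metric for $s\ge1$ as
$e^{2h}(ds^2+d\vartheta^2)$. Let $\bar h(s)$ be the mean of $h$ over
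$\vartheta$. From \eqref{eq:riesz},
\[
 \bar h=-\frac1{2\pi}\int\log\max\{|z|,|\zeta|\}\,d\nu+\text{const},
\]
so that $|\bar h'|\le1$, and
\[
 |h-\bar h|\le W(s):=C+\frac1{2\pi}\int\log\frac2{1-e^{-|s+\log|\zeta||}}\,d|\nu|(\zeta).
\]
Since $\frac4{2\pi}<1$, Jensen's inequality gives $\int_s^{s+1}e^{4W}\le C$ for
all $s\ge1$. A curve from $\{s=1\}$ to the cusp has length at least
$\int e^{\bar h-W}ds\ge C^{-1}\int e^{\bar h}ds$, so the last integral is
finite.

We may thus use $\sigma:=\int_s^\infty e^{\bar h}\in(0,\sigma_0]$ as a
coordinate, with $\sigma_0$ corresponding to $s=1$. The metric becomes
\[
 e^{2(h-\bar h)}\bigl(d\sigma^2+\ell(\sigma)^2d\vartheta^2\bigr),
 \qquad\ell:=e^{\bar h}.
\]
Here $\ell$ is $1$-Lipschitz with $\ell(0)=0$, and
$e^{h-\bar h}\le w(\sigma):=e^W$ with $w\in L^4(d\sigma)$.

\emph{Step 2: inserting a square.} Put
$b(\sigma):=\min\{\sigma,\sigma_0-\sigma\}$ and
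$Q:=\{(\sigma,y)\in\R^2:|y|\le b(\sigma)\}$. Cut $\Sigma$ along the ray
$\{\vartheta=0,\ 0\le\sigma\le\sigma_0\}$. Glue the upper and lower boundary of
$Q$ to the two sides of the cut, matching the values of $\sigma$. Doing this in
disjoint charts at all cusps gives a surface $\Sigma'$.

Define a measurable metric $g'$ on $\Sigma'$ to be
$d\sigma^2+\ell^2d\vartheta^2$ on the cut discs, the Euclidean metric on the
squares, and $g_*$ elsewhere. The circle at level $\sigma$ now has length
$2\pi\ell+2b$, which is a Lipschitz function comparable to $\sigma$.
Parametrising these circles proportionally to arclength shows that
$(\Sigma',g')$ is bi-Lipschitz equivalent to $(\Sigma,g_*)$.

\emph{Step 3: collapsing the square.} Let $\beta:\R\to[-\frac12,\frac12]$ be
increasing, with a dense set of jumps. On $Q$ put $\eta:=b(\sigma)-|y|\ge0$,
and let $\Theta(\sigma,y)$ be the unique $\tau$ with
\[
 \sigma\in\tau+\eta\,\bigl[\beta(\tau^-),\beta(\tau^+)\bigr].
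\]
The map $\tau\mapsto\tau+\eta\beta(\tau)$ increases with slope at least one.
Therefore $\Theta$ is Lipschitz and $|\Theta-\sigma|\le\eta/2$. In particular
$\Theta$ takes values in $[0,\sigma_0]$ and equals $\sigma$ on $\partial Q$.

For $\tau\in(0,\sigma_0)$ and $|a|\le\frac12$, the set
$\{\sigma-\tau=a\eta\}\subset Q$ is a $1$-Lipschitz graph over $|y|\le b(\tau)$
which joins the points $(\tau,\pm b(\tau))$. If $\beta$ is continuous at
$\tau$, then $\{\Theta=\tau\}$ is one such arc. If $\beta$ jumps at $\tau$,
then $\{\Theta=\tau\}$ is the closed lens between two such arcs. Each level arc
is a limit of lenses.

Let $\phi:\Sigma'\to\Sigma$ send a point of $Q$ to the point of the ray with
$\sigma=\Theta$, and let $\phi$ be the identity off the squares. This map is
continuous and onto. Define a weight on $\Sigma'$ by
\[
 \rho:=\begin{cases}
  w(\Theta)\,|\nabla\Theta|&\text{on the squares, and zero where }\nabla\Theta=0,\\
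  e^{h-\bar h}&\text{on the cut discs,}\\
  e^u&\text{elsewhere.}
 \end{cases}
\]
Off the squares, $\rho^2g'$ is the original metric. The coarea formula gives
$\int_Q\rho^4\le C\int w^4\,d\sigma$. Hence $\rho\in L^p(\Sigma')$ for some
$p>2$.

\emph{Step 4: the flow.} By the measurable Riemann mapping theorem
\cite{AIM09}, $g'$ is conformal for a complex structure on $\Sigma'$ whose
charts are quasiconformal. Such charts are bi-H\"older, and they preserve
$W^{1,2}$ and null sets. Let $\omega_0$ be the area measure of $\rho^2g'$. By
H\"older's inequality it gives mass at most $Cr^\alpha$ to coordinate discs of
radius $r$, for some $\alpha>0$. So its potentials are H\"older continuous.
Theorems \ref{thm:GZ} and \ref{thm:main} provide a Ricci flow on $\Sigma'$ with
$d_t\to d_{\omega_0}$ uniformly, where
\[
 \Lip(\omega_0)=\{F\in W^{1,2}(\Sigma'):\ |\nabla F|_{g'}\le\rho\text{ almost everywhere}\}.
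\]
It remains to show that $\Lip(\omega_0)$ consists exactly of the functions
$f\circ\phi$ with $f$ $1$-Lipschitz for $d_u$.

Let $f$ be $1$-Lipschitz. Along the ray it is absolutely continuous with
$|df/d\sigma|\le w$, so $|\nabla(f\circ\phi)|\le\rho$ on $Q$. Off the squares
the same bound holds by Lemma \ref{lemma:SobLip}. As $f\circ\phi$ is continuous
and the seams are Lipschitz curves, it lies in $\Lip(\omega_0)$.

Conversely, let $F\in\Lip(\omega_0)$. It is continuous. It is constant on each
lens, because $\rho$ vanishes there, and hence on every level set of $\Theta$.
So $F=f\circ\phi$ with $f$ continuous. We have $|\nabla f|\le e^u$ off the
rays, and continuity makes $f$ a Sobolev function across them, away from the
cusps. By Lemma \ref{lemma:SobLip}, $f$ is $1$-Lipschitz. Since $\Sigma'$ is
homeomorphic, and hence diffeomorphic, to $\Sigma$, this proves the orientable
case.

In the nonorientable case, perform Steps 1--3 on $\Sigma$ and Step 4 on the
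orientable double cover. By uniqueness the flow is invariant under the deck
transformation, so both the flow and the convergence descend.
\end{proof}

\subsection{Nonexistence with bounded total curvature}

The obstruction comes once more from the bound $K\ge-\frac1{2t}$. It forces a
very thin neck between two regions of area much larger than $t$ to be very long
at time $t$.

\begin{proof}[Proof of \textbf{Theorem \ref{thm:cusps}(ii)}]
Let $\varepsilon_k:=\exp(-8^k)$. We define a continuous function $\ell$ on
$[0,2]$, with $\ell(0)=0$ and $\ell=2-\sigma$ on $[1,2]$. For $k\ge1$, split
$[2^{-k},2^{-k+1}]$ into four equal quarters. Put $\ell=4^{-k}$ on the first
quarter (the $k$-th \emph{bulb}) and $\ell=\varepsilon_k$ on the third (the
$k$-th \emph{neck}), and let $\ell$ be affine on the other two. The slopes are
$O(2^{-k})$, so $\ell'$ has bounded variation and $\ell'(0^+)=0$. Therefore
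$d\sigma^2+\ell^2d\vartheta^2$ defines a compact Reshetnyak sphere $Y$ with one
cusp, at $\sigma=0$.

Suppose that a Ricci flow $(S^2,g(t))$ converges to $Y$ as $t\searrow0$, and
that $\int|K|\,dA\le C_0$ for all $t$. Constants below may depend on $C_0$ but
not on $k$. Fix a large $k$ and put $t_k:=16^{-k}$. Choose $s<t_k$ such that
the Gromov-Hausdorff distance between $(S^2,d_s)$ and $Y$ is much smaller than
$\varepsilon_k$. Let $x_0,x_1\in S^2$ correspond to the poles $\sigma=0$ and
$\sigma=2$. Then $r:=d_s(x_0,\cdot)$ approximates $\sigma$.

Let $f$ be the function of $r$ which passes affinely from $1$ to $0$ across the
middle half of the $k$-th neck, and is locally constant elsewhere. The region
where $f$ varies is covered by $C/\varepsilon_k$ balls of $d_s$-radius
$6\varepsilon_k$. By Lemma \ref{lemma:area}, its area at time $s$ is at most
$C\varepsilon_k$. Hence
\begin{equation}\label{eq:energy}
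 \int|\nabla f|^2\,dA\le C4^k\varepsilon_k .
\end{equation}
The Dirichlet energy is conformally invariant, so \eqref{eq:energy} also holds
at time $t_k$.

Next let $j\in\{k-1,k\}$, and let $a$ lie in the middle half of the $j$-th
bulb. The set $\{r=a\}$ separates $x_0$ from $x_1$. As we are on a sphere, so
does one of its components $\Gamma$. We claim that $\Gamma$ has $d_s$-diameter
at least $4^{-j}$. Otherwise it lies within distance $4^{-j}$ of a point
corresponding to some $q$ in the bulb. The meridian of $Y$ opposite to $q$
stays at distance at least $3\cdot4^{-j}$ from $q$. Approximating this meridian
by a chain of short $g(s)$-geodesics gives a path from $x_0$ to $x_1$ which
misses $\Gamma$, a contradiction.

By the coarea formula, both $\{f=1\}$ and $\{f=0\}$ have area at least
$8^{-k-1}$ at time $s$. Since $\partial_t\,dA=-2K\,dA$, these areas change by
at most $2C_0t_k$ up to time $t_k$. For large $k$ they therefore remain at
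least $8^{-k-2}$. Together with \eqref{eq:energy}, this bounds the first
nonzero eigenvalue of the Laplacian:
\[
 \lambda_1(g(t_k))\le C\,32^k\exp(-8^k).
\]
On the other hand, the diameters of $g(t_k)$ are bounded and
$K\ge-\frac1{2t_k}$. Theorem \ref{thm:LY} gives
$\lambda_1(g(t_k))\ge C^{-1}\exp(-C4^k)$. For large $k$ these two bounds are
incompatible.
\end{proof}

\begin{appendix}
\section{A comparison principle}

\begin{lemma}\label{lemma:comparison}
For $i=1,2$ let $\alpha_i(t)=\theta_t+a_i\omega_*+\ddc\phi_i(t)$ be smooth
families of K\"ahler forms with
$\dot\phi_i=\log(\alpha_i^n/\omega_*^n)-b_i$, where $a_1\le a_2$ and $b_1,b_2$
are constants. Then $\max_X(\phi_1-\phi_2)-(b_2-b_1)t$ is nonincreasing in $t$.
\end{lemma}
\begin{proof}
At a maximum point of $\phi_1-\phi_2$ we have $\alpha_1\le\alpha_2$, and hence
$\dot\phi_1-\dot\phi_2\le b_2-b_1$.
\end{proof}

\section{Other facts used in the proofs}

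\begin{lemma}\label{lemma:closed}
Let $\alpha_k\to\alpha$ be weakly convergent closed positive $(1,1)$-currents,
and let $f_k\in\Lip(\alpha_k)$ be bounded in $L^2$. Then a subsequence of $f_k$
converges in $L^2$, and every such limit lies in $\Lip(\alpha)$.
\end{lemma}
\begin{proof}
We have $\int|\nabla f_k|^2\le C\int\alpha_k\wedge\omega_*^{n-1}\le C$, so
Rellich's theorem applies. For each smooth positive $(n-1,n-1)$-form $\Omega$,
the functional $f\mapsto\int\sq f\wedge\Omega$ is weakly lower semicontinuous
on $W^{1,2}$.
\end{proof}

\begin{thm}{\rm(Tian-Zhang \cite{TZ06}.)}\label{thm:TZ}
The solution of \eqref{eq:krf} starting at a smooth K\"ahler form exists for as
long as its cohomology class, which is affine in $t$, remains K\"ahler.
\end{thm}

\begin{lemma}{\rm(B\l ocki-Ko\l odziej \cite{BK07}.)}\label{lemma:BK}
Let $v$ be plurisubharmonic with vanishing Lelong numbers. Then its
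convolutions with $\rho_\varepsilon$ in two holomorphic charts differ by a
function which tends to zero locally uniformly as $\varepsilon\searrow0$.
\end{lemma}

\begin{thm}{\rm(Li-Yau \cite{LY80}.)}\label{thm:LY}
There is a universal constant $C$ such that every closed Riemannian surface of
diameter $D$ with $K\ge-\Lambda$, where $\Lambda\ge0$, satisfies
$\lambda_1\ge C^{-1}D^{-2}e^{-CD\sqrt\Lambda}$.
\end{thm}

\begin{lemma}\label{lemma:area}
On a closed Riemannian surface, every ball of radius $r$ has area at most
$\bigl(\pi+\frac12\int|K|\,dA\bigr)r^2$.
\end{lemma}
\begin{proof}
In geodesic polar coordinates, up to the cut locus, the area element $J$
satisfies $J(0)=0$ and $J'(r)=1-\int_0^rKJ$. So the circle of radius $r$ has
length at most $r(2\pi+\int|K|\,dA)$. Now integrate in $r$.
\end{proof}
\end{appendix}

\end{document}
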